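\documentclass{amsart}
\usepackage[T1]{fontenc}
\usepackage[french,english]{babel}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\sA}{\mathcal{A}}
\newcommand{\sM}{\mathcal{M}}
\newcommand{\sN}{\mathcal{N}}
\newcommand{\sO}{\mathcal{O}}
\newcommand{\sR}{\mathcal{R}}
\newcommand{\sV}{\mathcal{V}}
\newcommand{\eps}{\epsilon}
\newcommand{\perm}{\operatorname{perm}}
\newcommand{\per}{\operatorname{per}}
\newcommand{\Pf}{\operatorname{Pf}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\rank}{\operatorname{rank}}
\newcommand{\ini}{\operatorname{in}}
\newcommand{\Jet}{\operatorname{Jet}}
\newtheorem{theorem}{Theorem}
\newtheorem{theoreme}{Th\'eor\`eme}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
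\theoremstyle{remark}
\newtheorem{example}{Example}

\title[Coefficients of the min-plus characteristic polynomial]{Coefficients of the min-plus characteristic polynomial in quasi-polynomial time}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{Min-plus algebra, characteristic polynomial, bideterminant, optimal assignment problem, exact matching, Newton polytope, weight scaling, maximum cut}
\subjclass[2020]{Primary 15A80. Secondary 15A22, 68W20, 90C27}

\begin{document}
\selectlanguage{english}
\begin{abstract}
The generic orders of magnitude of the coefficients of the determinant of a perturbed matrix pencil form its min-plus characteristic polynomial. Computing this polynomial is a minimum-weight exact matching problem, for which the known algebraic algorithms take a time exponential in the number of digits of the weights. We give a randomized algorithm that computes all the coefficients in quasi-polynomial time, for weights written in binary. The method is a scaling procedure which keeps a few Taylor coefficients of a determinant at a random point, in place of dual variables. It also solves minimum-weight exact matching in general graphs in quasi-polynomial time. For binary weights, it gives randomized polynomial-time algorithms for the min-plus bideterminant, for optimal perfect matchings with a prescribed label in a fixed finite abelian group, and for maximum cuts on a fixed surface.\\[1em]
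\selectlanguage{french}
\begin{center}{\bf Coefficients du polyn\^ome caract\'eristique min-plus}\\{\bf en temps quasi-polynomial}\end{center}\ \\
{\sc R\'esum\'e.}\/
Nous donnons un algorithme probabiliste qui calcule en temps quasi-polynomial tous les coefficients du polyn\^ome caract\'eristique min-plus d'un faisceau, les poids \'etant \'ecrits en binaire. La m\^eme m\'ethode r\'esout en temps quasi-polynomial le probl\`eme du couplage exact de poids minimal. Elle fournit en temps polynomial le bid\'eterminant min-plus, ainsi qu'une coupe de poids maximal dans un graphe trac\'e sur une surface fix\'ee.
\end{abstract}
\selectlanguage{english}
\maketitle
\sloppy

\begin{center}\bf Abridged French version\end{center}
\selectlanguage{french}
Soit $\sA_\eps$ un faisceau de matrices $n\times n$, de degr\'e $d$, dont on conna\^it les exposants dominants lorsque $\eps$ tend vers $0$. Ces exposants d\'efinissent un polyn\^ome caract\'eristique min-plus $P_A$. Son coefficient $(P_A)_k$ est l'exposant g\'en\'erique du coefficient de $X^k$ dans $\det\sA_\eps$. Le polygone de Newton de $P_A$ s'obtient en temps polynomial. Akian, Bapat et Gaubert~\cite{ABG04} ont signal\'e que la complexit\'e du calcul des autres coefficients \'etait inconnue. Notons $P_A^+$ et $P_A^-$ les contributions des permutations paires et impaires.

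\begin{theoreme}
Si les exposants finis sont des entiers de valeur absolue au plus $W$, un algorithme probabiliste calcule $(P_A)_k$, $(P_A^+)_k$ et $(P_A^-)_k$ en temps $(n(d+1))^{O(\log(k+2))}(\log W)^{O(1)}$.
\end{theoreme}

L'algorithme lit les poids chiffre par chiffre. Il ne conserve que les premiers termes en $\eps$ de certains coefficients de Taylor, pris en un point al\'eatoire. Ceux qui manquent \`a chaque \'etape sont reconstruits, sans perte de pr\'ecision, en compl\'etant des matrices de petit rang. L'existence d'un algorithme polynomial pour $k$ quelconque reste ouverte.

\par\medskip\centerline{\rule{2cm}{0.2mm}}\medskip
\selectlanguage{english}

Let
\[
\sA_\eps=\sA_{\eps,0}+X\sA_{\eps,1}+\cdots+X^d\sA_{\eps,d}
\]
be a pencil of complex $n\times n$ matrices, $n\ge2$, depending on a small parameter $\eps>0$. Suppose that
\[
(\sA_{\eps,l})_{ij}=(a_l)_{ij}\,\eps^{(A_l)_{ij}}+o(\eps^{(A_l)_{ij}})\enspace,
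\]
where the exponent $+\infty$ stands for a zero entry. The coefficient of $X^k$ in $\det\sA_\eps$ then has the form
\begin{equation}\label{e-asym}
\pi_k\,\eps^{(P_A)_k}+o(\eps^{(P_A)_k})\enspace.
\end{equation}
Here $P_A$ is the min-plus characteristic polynomial, defined below, and $\pi_k$ is a polynomial in the $(a_l)_{ij}$, which is nonzero when $(P_A)_k$ is finite. Our problem is to compute~\eqref{e-asym}.

Akian, Bapat and Gaubert~\cite{ABG04} showed that the corners of $P_A$ are the generic leading exponents of the eigenvalues of $\sA_\eps$. The corners depend only on the Newton polygon of $P_A$, which is found in polynomial time by solving assignment problems~\cite{BB03,GK10}. The same authors pointed out that no polynomial algorithm was known for the whole sequence of coefficients. This question goes back at least to Burkard and Butkovi\v{c}~\cite{BB03}. It contains the best principal submatrix problem, or job rotation problem~\cite{BL07,But10}, and it is recorded again as open in~\cite{ABG16,AGKT24}.

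When all exponents are $0$ or $+\infty$, it is the bipartite case of the exact matching problem of Papadimitriou and Yannakakis~\cite{PY82}. Mulmuley, Vazirani and Vazirani~\cite{MVV87} solved that problem in randomized polynomial time; the recent preprints~\cite{Du26,Goe26} concern its derandomization. The algebraic method also handles integer weights bounded by $W$, by computing with polynomials in $\eps$ of degree about $nW$~\cite{CGM92}. Its cost is polynomial in $W$, hence exponential in the length of the weights. The same obstacle appears for matchings and $T$-joins with a parity constraint~\cite{SS22,EHTW25}, for optimal odd permutations and shortest even directed cycles~\cite{BHK22}, and for maximum cuts on surfaces~\cite{GLV01}.

We show that the dependence on $W$ can be made polylogarithmic in all these problems. Theorem~\ref{th-1} computes $P_A$ in randomized quasi-polynomial time. It follows from Theorem~\ref{th-2}, which minimizes a linear form over the Newton polytope of any polynomial whose derivatives satisfy certain rank inequalities. Corollaries~\ref{cor-1}--\ref{cor-3} give the other applications.

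We begin with the min-plus notation. On $\R\cup\{+\infty\}$, the sum $\oplus$ is the minimum, and the product is the usual addition. The \emph{characteristic polynomial} of $A=A_0\oplus XA_1\oplus\cdots\oplus X^dA_d$ is its min-plus permanent $P_A=\perm A$, regarded as a formal polynomial in $X$. Explicitly, call \emph{term} a permutation $\sigma$ together with integers $l_1,\ldots,l_n\in\{0,\ldots,d\}$. Its \emph{degree} is $\sum_i l_i$ and its \emph{weight} is $\sum_i(A_{l_i})_{i\sigma(i)}$. Then $(P_A)_k$ is the least weight of a term of degree $k$. Keeping only the even, or only the odd, permutations defines $P_A^+$ and $P_A^-$, so that $P_A=P_A^+\oplus P_A^-$. For $d=0$, the pair $(P_A^+,P_A^-)$ is the \emph{bideterminant} of Gondran and Minoux~\cite{GM84}.

Throughout, finite weights are integers of absolute value at most $W$, with $W\ge2$, and logarithms are in base $2$. A \emph{randomized algorithm} always stops within the stated time, and is correct with probability at least $3/4$. The answers of our algorithms are uniquely specified, so repetition and a majority vote reduce the error at will.

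\begin{theorem}\label{th-1}
Given $A$ and $0\le k\le nd$, a randomized algorithm computes $(P_A)_k$, $(P_A^+)_k$ and $(P_A^-)_k$, with terms attaining those which are finite, in time
\[
(n(d+1))^{O(\log(k+2))}\,(\log W)^{O(1)}\enspace.
\]
In particular, the formal polynomials $P_A$, $P_A^+$, $P_A^-$ can be computed in randomized quasi-polynomial time, and the bideterminant in randomized polynomial time. Given also the matrices $a_l$, the number $\pi_k$ in~\eqref{e-asym} can be computed by a randomized algorithm within the same bound, counting each operation in $\C$ as one step.
\end{theorem}

It follows that the computation of $P_A$, and the job rotation problem, are not NP-hard, unless every problem in NP has a randomized quasi-polynomial algorithm.

\begin{example}
For $u,v>0$, let
\[
\sA_\eps=\begin{bmatrix}\eps^u+X&1&0\\ \eps^v&X&1\\ 1&0&X\end{bmatrix}\enspace,\qquad
\det\sA_\eps=X^3+\eps^uX^2-\eps^vX+1\enspace.
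\]
Then $P_A^+=X^3\oplus uX^2\oplus0$ and $P_A^-=vX$. The Newton polygon is a horizontal segment, whatever $u$ and $v$ are. It only tells us that the three eigenvalues are of order $\eps^0$. The two coefficients above the polygon give the order $\eps^u$ of the sum of the eigenvalues, and the order $\eps^v$ of the sum of their inverses.
\end{example}

To state the general result, let $\F$ be a field and let $f=\sum_\mu f_\mu y^\mu\in\F[y_1,\ldots,y_N]$, with $N\ge1$. For $w\in\Z^N$, put
\[
\hat f(w)=\min\{\langle w,\mu\rangle\mid f_\mu\ne0\}\enspace,\qquad
\ini_wf=\sum_{\langle w,\mu\rangle=\hat f(w)}f_\mu y^\mu\enspace.
\]
For $f=0$, these are $+\infty$ and $0$. We write $\supp\alpha=\{i\mid\alpha_i\ne0\}$. The vector $\alpha_S$ agrees with $\alpha$ on the set $S$ and vanishes elsewhere. Derivatives are taken in the sense of Hasse, which is valid in every characteristic:
\[
f(y+z)=\sum_\alpha(\partial^\alpha f)(y)\,z^\alpha\enspace,\qquad
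\partial^\beta\partial^\alpha=\binom{\alpha+\beta}{\beta}\partial^{\alpha+\beta}\enspace.
\]
The last binomial coefficient is $1$ when $\alpha$ and $\beta$ have disjoint supports. We abbreviate $\sum_{i\le b}\binom ai$ to $\binom a{\le b}$.

Let $m,r\ge1$ be integers. For $J\subset\{1,\ldots,N\}$ and $s\ge1$, form the matrix
\[
H_{J,s}(f)=(\partial^{\mu+\nu}f)_{\mu,\nu}\enspace,\qquad \mu,\nu\in\{0,\ldots,r\}^N\enspace.
\]
Its rows are indexed by the $\mu$ whose support avoids $J$ and has at most $s$ elements. Its columns are indexed by the $\nu$ with support in $J$. We call $f$ \emph{$(m,r)$-thin} if it has degree at most $r$ in each variable and if, for all $J$ and $s$,
\begin{equation}\label{e-thin}
\rank H_{J,s}(f)\le m\binom{r|J|}{\le rs}\enspace,
\end{equation}
the rank being taken over $\F(y)$. The point is that this bound does not involve $N$. Thinness is preserved by extension of $\F$, and the parameters $m$ add when polynomials are added.

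\begin{theorem}\label{th-2}
For every $r$, there is a constant $\kappa$ with the following property. Let $f\in\F[y_1,\ldots,y_N]$ be $(m,r)$-thin, and given by $m$ and an oracle for its values. Let $w\in\Z^N$ with $|w_i|\le W$. Put
\[
Q=\lceil(N+1)^{\kappa\log 2m}\log W\rceil\enspace,
\]
and suppose that a set $\Omega$ of $Q$ elements of $\F$ is available. Then a randomized algorithm computes $\hat f(w)$, the exponent of a monomial of $\ini_wf$ if $f\neq0$, and the value of $\ini_wf$ at any given point of $\F^N$. It uses at most $Q$ oracle calls and field operations, and $Q^{O(1)}$ other bit operations.
\end{theorem}

The algorithm reads $w$ digit by digit. For the current weight vector $v$, it stores the first few terms in $t$ of some Taylor coefficients of $f(t^{v_1}y_1,\ldots,t^{v_N}y_N)$ at a random point, namely those involving at most $c=O(\log 2m)$ variables. Changing one weight requires coefficients involving $c+1$ variables. The inequalities~\eqref{e-thin} let us recover these with no loss of precision in $t$, so the amount of stored data never grows.

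Several ingredients have precedents. Scaling of weights is classical~\cite{Gab85}, and Hirai and Ikeda~\cite{HI20} used it for the degree of noncommutative determinants, where a duality theory is available. Ranks of matrices of derivatives are a standard tool for circuit lower bounds~\cite{NW97}, and unbalanced partitions of the variables are exploited in~\cite{LST21}. Guo, Kumar, Saptharishi and Solomon~\cite{GKSS22} reconstruct a polynomial from an algebraic relation between its derivatives. The reconstruction of a single determinant with rank-one coefficients from its values is treated in~\cite{ACG26}.

We now prove Theorem~\ref{th-2}. Assume that $f\ne0$. For $v\in\Z^N$, put
\[
F_v(t,y)=t^{-\hat f(v)}f(t^{v_1}y_1,\ldots,t^{v_N}y_N)\in\F[t,y]\enspace,
\]
so that $F_v(0,y)=\ini_vf\ne0$. Derivatives always act on $y$. Let $h$ be the least positive integer such that $2^h\ge2(6h)^r$, and set
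\[
s=\lceil\log 2m\rceil\enspace,\qquad c=(2^h+2h)s-1\enspace.
\]
Since $h$ depends only on $r$, we have $c=O(\log 2m)$ for fixed $r$. Given a point $p\in\F^N$ and a precision $\omega\ge1$, define
\[
\Jet_j(v,\omega)=\bigl(\partial^\alpha F_v(t,p)\bmod t^\omega\bigr)_{\alpha\in\{0,\ldots,r\}^N,\ |\supp\alpha|\le j}\enspace.
\]
This family has at most $(rN+1)^j$ members. Derivatives with some $\alpha_i>r$ are zero.

\begin{lemma}[Completion]\label{l-comp}
For all $v$ and $\omega$, there is a nonzero polynomial $\Delta_{v,\omega}\in\F[y]$, of degree at most $\omega(rN+1)^{O(c)}$, with the following property. If $\Delta_{v,\omega}(p)\ne0$, then $\Jet_{c+1}(v,\omega)$ can be computed from $\Jet_c(v,\omega)$ alone, in $\omega^{O(1)}(rN+1)^{O(c)}$ field operations.
\end{lemma}

\begin{proof}
There is nothing to do if $N\le c$. Otherwise, fix $\alpha\in\{0,\ldots,r\}^N$ with $|\supp\alpha|=c+1$. We shall compute $\partial^\alpha F_v(t,p)$ in the ring $\sO=\F[t]/(t^\omega)$.

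\emph{A matrix with dependent rows and dependent columns.} Let $I$ consist of the first $2^hs$ elements of $\supp\alpha$, and $J$ of the other $2hs$. Define
\[
G(y)=\bigl(\partial^{\alpha_{S\cup U}}F_v(t,y)\bigr)_{S,U}\enspace,\qquad
S\subset I,\ |S|=s,\quad U\subset J,\ |U|=hs\enspace.
\]
As $\binom ab\ge(a/b)^b$, this matrix has at least $2^{hs}$ rows and at least $2^{hs}$ columns. It is obtained from a submatrix of $H_{J,s}(f)$ by substituting $t^{v_i}y_i$ for $y_i$, and multiplying rows and columns by powers of $t$. By~\eqref{e-thin} and the estimate $\binom a{\le b}\le(ea/b)^b$, its rank over $\F(t,y)$ is at most
\[
m\binom{2rhs}{\le rs}<2^s(6h)^{rs}\le2^{hs}\enspace.
\]
Hence, for every $p$, the matrix $G(p)$ has a nonzero left null vector and a nonzero right null vector over $\F(t)$. We can scale each to a vector over $\F[t]$ not divisible by $t$. So, over $\sO$, the matrix $G(p)$ has a left null vector with an invertible coordinate, and a right null vector with an invertible coordinate.

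The entries of $G(p)\bmod t^\omega$ belong to $\Jet_c(v,\omega)$, because $(h+1)s\le c$. By linear algebra over $\F$, the algorithm finds two null vectors over $\sO$ with this property. Let $S_0$ and $U_0$ index an invertible coordinate of the left and of the right one.

\emph{Lifting the dependences.} Expanded in powers of $t$, the maps $x\mapsto G(y)^{T}x$ and $x\mapsto G(y)x$ modulo $t^\omega$ are represented by two matrices over $\F[y]$. In each, choose a nonzero minor of maximal order, with the convention that an empty minor is $1$. Define $\Delta_{v,\omega}$ as the product of these minors over all $\alpha$. The minors have order at most $2^{c+1}\omega$ and entries of degree at most $rN$, which gives the degree bound. They are used only in the analysis.

Suppose that $\Delta_{v,\omega}(p)\ne0$. Write either matrix as $\left[\begin{smallmatrix}L_1&L_2\\L_3&L_4\end{smallmatrix}\right]$, where $\det L_1$ is the chosen minor. Then $L_4=L_3L_1^{-1}L_2$, and $L_1(p+z)$ is invertible over $\F[[z_1,\ldots,z_N]]$. Both at $y=p$ and at $y=p+z$, the kernel therefore consists of the vectors $(-L_1^{-1}L_2x,x)$. In particular, each of the two null vectors found above is the value at $z=0$ of a null vector of $G(p+z)$ over $\sO[[z]]$.

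Put $T=\supp\alpha\setminus(S_0\cup U_0)$, and pass to the quotient
\[
\sR=\sO[z_i\mid i\in T]\big/(z_i^{\alpha_i+1}\mid i\in T)
\]
of $\sO[[z]]$, in which the other $z_i$ are set to zero. This ring is local, so the coordinates $S_0$ and $U_0$ of the lifted vectors are invertible. Placing row $S_0$ and column $U_0$ last, we obtain over $\sR$
\begin{equation}\label{e-block}
G(p+z)=\begin{bmatrix}G'&g\\ g'&\theta\end{bmatrix}\enspace,
\end{equation}
where the last row is an $\sR$-linear combination of the other rows, and the last column is an $\sR$-linear combination of the other columns.

\emph{Recovering the last entry.} The $(S,U)$ entry of~\eqref{e-block} is
\[
\sum_{\beta\le\alpha_T}\binom{\alpha_{S\cup U}+\beta}{\beta}\,
\partial^{\alpha_{S\cup U}+\beta}F_v(t,p)\;z^\beta\enspace.
\]
If $(S,U)\ne(S_0,U_0)$, then $S\cup U\cup T$ misses an element of $S_0\cup U_0$, because $|S|=|S_0|$ and $|U|=|U_0|$. All derivatives in this entry then involve at most $c$ variables. Thus $G'$, $g$ and $g'$ are known.

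The algorithm solves $\lambda G'=g'$ for a row vector $\lambda$ over $\sR$. A solution exists, by the dependence of the last row. By the dependence of the last column, there is a vector $x$ with $G'x=g$ and $g'x=\theta$. So every solution $\lambda$ satisfies
\[
\lambda g=\lambda G'x=g'x=\theta\enspace.
\]
This determines $\theta$. Its coefficient of $z^{\alpha_T}$ is $\partial^\alpha F_v(t,p)\bmod t^\omega$, since $T$ is disjoint from $S_0\cup U_0$.

All the linear systems, written over $\F$, have size at most $2^{c+1}(r+1)^{c+1}\omega$. There are at most $(rN+1)^{c+1}$ indices $\alpha$, and the bound on the cost follows.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th-2}]
Draw $p$ uniformly from $\Omega^N$. If $f(p)=0$, declare that $f=0$. This is always correct for the zero polynomial, so we assume $f\neq0$ from now on.

Let $w^{(j)}$ be the vector $2^{-j}w$ with its coordinates rounded towards zero, and let $j_0=\lfloor\log W\rfloor+1$. Then $w^{(j_0)}=0$, $w^{(0)}=w$, and $w^{(j-1)}-2w^{(j)}\in\{-1,0,1\}^N$. So we can go from $0$ to $w$ in $j_0$ phases, each made of one doubling $v\mapsto2v$ and at most $N$ unit steps $v\mapsto v\pm e_i$. We maintain $\hat f(v)$ and $\Jet_c(v,\omega)$, with $\omega=\omega_0:=rN+1$ at the start of each phase.

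\emph{Initialization.} We have $\hat f(0)=0$ and $F_0=f$. For each set of at most $c$ variables, we fix the others at $p$ and interpolate from at most $(r+1)^c$ values of $f$. This gives $\Jet_c(0,\omega_0)$.

\emph{Doubling.} We have $\hat f(2v)=2\hat f(v)$ and $F_{2v}(t,y)=F_v(t^2,y)$. So $\Jet_c(v,\omega)$ gives $\Jet_c(2v,2\omega)$.

\emph{Unit step.} Let $v'=v\pm e_i$ and $\omega>r$. Write $F_v=\sum_{k=0}^rg_ky_i^k$, with $g_k$ free of $y_i$, and put
\[
\tilde F=\sum_{k=0}^rt^kg_ky_i^k\quad\text{if }v'=v+e_i\enspace,\qquad
\tilde F=\sum_{k=0}^rt^{r-k}g_ky_i^k\quad\text{if }v'=v-e_i\enspace.
\]
Then $\tilde F=t^\delta F_{v'}$, where $\delta=\hat f(v')-\hat f(v)$ in the first case and $\delta=r+\hat f(v')-\hat f(v)$ in the second. In both cases $0\le\delta\le r$.

Compute $\Jet_{c+1}(v,\omega)$ by Lemma~\ref{l-comp}. For every $\beta$ with $\beta_i=0$ and $|\supp\beta|\le c$, the identity
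\[
\sum_k\partial^\beta g_k(t,p)\,y_i^k=\sum_k\partial^{\beta+ke_i}F_v(t,p)\,(y_i-p_i)^k
\]
gives all the $\partial^\beta g_k(t,p)$ modulo $t^\omega$. From these we get $\partial^\alpha\tilde F(t,p)\bmod t^\omega$ whenever $|\supp\alpha|\le c$. If $(\ini_{v'}f)(p)\ne0$, then $\delta$ is the order in $t$ of $\tilde F(t,p)$, which we can read because $\omega>r$. This yields $\hat f(v')$ and, after division by $t^\delta$ and truncation, $\Jet_c(v',\omega-r)$.

\emph{Correctness and cost.} In a phase, the precision rises to $2\omega_0$ and then falls by $r$ at most $N$ times. It therefore exceeds $r$ before each unit step, and is at least $\omega_0$ at the end, where we truncate to $\omega_0$.

The sequence of pairs $(v,\omega)$ has length $O(N\log W)$ and does not depend on $p$. Let $\Delta$ be the product of the polynomials $\Delta_{v,\omega}\cdot\ini_vf$ over these pairs. It is nonzero, of degree at most $(rN+1)^{O(c)}\log W$. If $\Delta(p)\ne0$, every step is correct and we obtain $\hat f(w)$. (If a step cannot be performed, the algorithm stops with an arbitrary answer.) By the Schwartz--Zippel lemma~\cite{Sch80}, $\Delta(p)=0$ has probability at most $(\deg\Delta)/|\Omega|$. The number of oracle calls and field operations is $(rN+1)^{O(c)}\log W$.

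\emph{A minimizer and the initial form.} Apply this procedure to the weights $w'_i=(r+1)^Nw_i+(r+1)^{i-1}$. The remainder of $\hat f(w')$ modulo $(r+1)^N$, written in base $r+1$, is the exponent of a monomial of $\ini_wf$.

The final jet of the run with weights $w$ contains $F_w(0,p)=(\ini_wf)(p)$. To evaluate $\ini_wf$ at a given point $b$, run the procedure at the points $b+\tau p$, for $rN+1$ distinct nonzero values of $\tau$, and interpolate to $\tau=0$. Each of these points is uniformly distributed on a product of sets of size $|\Omega|$, so the same error bound applies to each run. For $\kappa$ large enough in terms of $r$, the total error probability is at most $1/4$ and the total cost is as stated.
\end{proof}

It remains to produce thin polynomials. For Pfaffians, the argument is the integration by parts which underlies Wick's formula.

\begin{lemma}[Pfaffians and determinants]\label{l-pf}
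Let $B=B_0+y_1B_1+\cdots+y_NB_N$, where the $B_i$ are alternating $2n\times2n$ matrices over $\F$ and $\rank B_i\le r$ for $i\ge1$. Then $\Pf B$ is $(1,r)$-thin. So is $\det(C_0+y_1C_1+\cdots+y_NC_N)$, if $\rank C_i\le r/2$ for $i\ge1$.
\end{lemma}

\begin{proof}
The second assertion follows from the first, with $B_i=\left[\begin{smallmatrix}0&C_i\\-C_i^T&0\end{smallmatrix}\right]$. We may assume that $f=\Pf B$ is nonzero, so that $B$ is invertible over $\F(y)$.

Work in the exterior algebra over $\F(y)$ with generators $\xi_1,\ldots,\xi_{2n}$, and write $\xi_L$ for the ordered product over a set $L$. For an alternating matrix $M$, put
\begin{equation}\label{e-E}
E(M)=\prod_{u<v}(1+M_{uv}\xi_u\xi_v)\enspace.
\end{equation}
This element is central, and $E(M+M')=E(M)E(M')$. Its coefficient of $\xi_L$ is the principal Pfaffian of $M$ on $L$. Let $\varphi(\zeta)$ be the coefficient of $\xi_1\cdots\xi_{2n}$ in $E(B)\zeta$. Write $E(zB_i)=\sum_kz^k\zeta_{i,k}$. The element $\zeta_{i,k}$ has degree $2k$, and it vanishes if $2k>r$. With $\zeta_\mu=\prod_i\zeta_{i,\mu_i}$, we have $\partial^\mu f=\varphi(\zeta_\mu)$. This gives the bound on the degrees, and
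\begin{equation}\label{e-H}
H_{J,s}(f)=\bigl(\varphi(\zeta_\mu\zeta_\nu)\bigr)_{\mu,\nu}\enspace.
\end{equation}

Let $\iota_u$ be the antiderivation which sends $\xi_u$ to $1$ and the other generators to $0$, and let $\iota_K$ be the ordered product over a set $K$. Define the row vectors
\[
[L,K]=\bigl(\varphi(\xi_L\,\iota_K\zeta_\nu)\bigr)_\nu\enspace.
\]
Every row of~\eqref{e-H} is a linear combination of vectors $[L,\emptyset]$ with $|L|\le rs$.

From~\eqref{e-E}, we get $\iota_uE(M)=(M\xi)_uE(M)$, where $(M\xi)_u=\sum_vM_{uv}\xi_v$. The top coefficient of $\iota_u(E(B)\zeta)$ is zero, hence
\[
\varphi((B\xi)_u\,\zeta)=-\varphi(\iota_u\zeta)\enspace,\qquad\text{so}\qquad
\varphi(\xi_v\zeta)=-\sum_u(B^{-1})_{vu}\,\varphi(\iota_u\zeta)\enspace.
\]
Apply this to the first factor of $\xi_L$, and expand by the Leibniz rule. We find that $[L,K]$, for $L\ne\emptyset$, is a combination of vectors $[L',K']$ with $|L'|<|L|$ and $|L'|+|K'|\le|L|+|K|$. By induction, the rows of~\eqref{e-H} lie in the span of the vectors $[\emptyset,K]$ with $|K|\le rs$.

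Finally, put $\iota_x=\sum_ux_u\iota_u$ for a vector $x$. If $x$ belongs to $Z=\bigcap_{i\in J}\ker B_i$, then $\iota_xE(zB_i)=0$ for $i\in J$, so $\iota_x\zeta_\nu=0$ for every column $\nu$. The alternating multilinear map
\[
(x^1,\ldots,x^j)\mapsto\bigl(\varphi(\iota_{x^1}\cdots\iota_{x^j}\zeta_\nu)\bigr)_\nu
\]
thus depends on its arguments only modulo $Z$, which has codimension at most $r|J|$. So the $[\emptyset,K]$ with $|K|=j$ span a space of dimension at most $\binom{r|J|}{j}$. Summing over $j\le rs$ gives~\eqref{e-thin}.
\end{proof}

\begin{lemma}[Extraction of coefficients]\label{l-coef}
Let $D=\sum_lX^lD_l$, with $D_l\in\F[y]$, be $(m,r)$-thin over the field $\F(X)$. Then, over $\F$, the polynomial $D_k$ is $((k+1)m,r)$-thin, and $\sum_{l\equiv k\ (\mathrm{mod}\ q)}D_l$ is $(qm,r)$-thin.
\end{lemma}

\begin{proof}
Let $\rho$ be the rank of $H_{J,s}(D)$. Over the principal ideal domain $\F(y)[X]$, this matrix factors as $(\sum_iX^iL_i)(\sum_jX^jM_j)$, where the $L_i$ have $\rho$ columns. Then $H_{J,s}(D_k)=\sum_{i=0}^kL_iM_{k-i}$ has rank at most $(k+1)\rho$. For the second assertion, sum the $L_i$ and the $M_j$ over each residue class modulo $q$. The matrix in question becomes a sum of $q$ products, each of rank at most $\rho$.
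\end{proof}

Return to the pencil $A$. Introduce a variable $y_{lij}$ for each finite exponent $(A_l)_{ij}$, and let $C$ be the matrix with entries $C_{ij}=\sum_lX^ly_{lij}$. Let $D^+$ and $D^-$ be the sums of $\prod_iC_{i\sigma(i)}$ over the even and over the odd permutations. With $\per$ the ordinary permanent,
\[
2D^\pm=\per C\pm\det C\enspace.
\]
Distinct terms of finite weight give distinct monomials. Lemmas~\ref{l-pf} and~\ref{l-coef}, applied to $\det C$, are enough for $P_A$. To separate the two parities we compute modulo $4$, as in~\cite{Val79,BHK22}.

\begin{lemma}[Even and odd permutations]\label{l-par}
The reductions of $D^+$ and $D^-$ modulo $2$ are $(2,4)$-thin over $\F_2(X)$.
\end{lemma}

\begin{proof}
Let $\sV$ be the localization of $\Z[X,y]$ at the prime ideal $(2)$. Its residue field is $\F_2(X,y)$. We may assume that some term has finite weight. Then $\det C$ is not divisible by $2$, so the symmetric matrix $B=\left[\begin{smallmatrix}0&C\\C^T&0\end{smallmatrix}\right]$ is invertible over $\sV$.

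We follow the proof of Lemma~\ref{l-pf} in the \emph{commutative} algebra $\sV[\xi_1,\ldots,\xi_{2n}]/(\xi_1^2,\ldots,\xi_{2n}^2)$. Define $E$, $\varphi$ and $\zeta_\mu$ by the same formulas. Then~\eqref{e-H} holds for $f=\per C$. The variable $y_{lij}$ contributes the factor $X^l\xi_i\xi_{n+j}$ to $\zeta_\mu$ if its exponent is $1$, and the factor $0$ if its exponent is larger.

For $\zeta=\zeta'+\xi_u\zeta''$, with $\zeta'$ and $\zeta''$ free of $\xi_u$, put $\iota_u\zeta=\zeta''$. These operators commute and have square zero. Direct expansion gives
\begin{equation}\label{e-leib}
\iota_u(\zeta\eta)=(\iota_u\zeta)\eta+\zeta(\iota_u\eta)-2\xi_u(\iota_u\zeta)(\iota_u\eta)\enspace.
\end{equation}
Let $\lambda_u=(B\xi)_u$, which is free of $\xi_u$. We have $E(B)=E'(1+\xi_u\lambda_u)$ with $E'$ free of $\xi_u$, hence $E(B)\lambda_u\zeta=E'\lambda_u\zeta+E(B)\xi_u\lambda_u^2\zeta$. Both $E'\lambda_u\zeta$ and $E(B)\zeta''$ have the same top coefficient as $E'\lambda_u\xi_u\zeta''$. Therefore
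\begin{equation}\label{e-parts}
\varphi(\lambda_u\zeta)=\varphi(\iota_u\zeta)+\varphi(\xi_u\lambda_u^2\zeta)\enspace.
\end{equation}
Since the generators have square zero, $\xi_u\lambda_u^2$ is twice an element of degree $3$.

Define $[L,K]$ as before. Let $\sM_j$ be the $\sV$-module generated by the $[L,K]$ with $|L|+|K|\le j$, and let $\sN_j$ be generated by those with $L=\emptyset$. We claim that
\[
\sM_j\subset\sN_j+2\sM_{j+2}\enspace.
\]
Indeed, if $L\neq\emptyset$, write one factor of $\xi_L$ as a $\sV$-linear combination of the $\lambda_u$, and apply~\eqref{e-parts}, then~\eqref{e-leib}. Modulo $2\sM_{j+2}$, this expresses a generator $[L,K]$ of $\sM_j$ through generators of $\sM_j$ with smaller $|L|$. The claim follows by induction on $|L|$.

The rows of $H_{J,s}(\per C)$ belong to $\sM_{2s}$. Applying the claim twice, we see that they belong to $\sN_{2s+2}+4\sM_{2s+4}$. The elements $\zeta_\nu$ together involve at most $2|J|$ generators, and $[\emptyset,K]=0$ unless $K$ consists of their indices. So $H_{J,s}(\per C)$ is congruent modulo $4$ to a matrix of rank at most
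\[
\binom{2|J|}{\le 2s+2}\le\binom{4|J|}{\le4s}=:\rho\enspace.
\]
By Lemma~\ref{l-pf} over $\Q(X)$, the rank of $H_{J,s}(\det C)$ is also at most $\rho$. Thus $2H_{J,s}(D^\pm)-4Y$ has rank at most $2\rho$, for some matrix $Y$ over $\sV$. The same bound holds for $H_{J,s}(D^\pm)-2Y$, and hence for its reduction modulo $2$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th-1}]
We may assume that some exponent is finite. There are $N\le n^2(d+1)$ variables. Give $y_{lij}$ the weight $w_{lij}=(A_l)_{ij}$, and let $f^\pm$ be the coefficient of $X^k$ in $D^\pm$, reduced modulo $2$. Its monomials correspond bijectively to the terms of degree $k$, of finite weight and of the given parity. Hence $\widehat{f^\pm}(w)=(P_A^\pm)_k$. By Lemmas~\ref{l-par} and~\ref{l-coef}, $f^\pm$ is $(2k+2,4)$-thin.

Apply Theorem~\ref{th-2} over $\F_{2^\ell}$, where $\ell$ is the least integer with $2^\ell\ge\max(Q,nd+1)$. This field can be constructed by exhaustive search within the allotted time. For the oracle, we use the following result of Bj\"orklund, Husfeldt and Kaski~\cite[\S3]{BHK22}: given an $n\times n$ matrix $M$ over $\F_{2^\ell}$, the sum of $\prod_iM_{i\sigma(i)}$ over the odd permutations can be computed in time polynomial in $n$ and $\ell$. Adding $\det M$ gives the sum over the even permutations. Interpolation at $nd+1$ values of $X$ then evaluates $f^\pm$. We obtain $(P_A^\pm)_k$ and optimal terms in the stated time, and $(P_A)_k$ is the smaller of the two values.

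For the last assertion, let $f\in\C[y]$ be the coefficient of $X^k$ in $\det C$. It is $(k+1,2)$-thin by Lemmas~\ref{l-pf} and~\ref{l-coef}, and it is evaluated by interpolation. Expanding $\det\sA_\eps$ shows that $\pi_k$ is the value of $\ini_wf$ at $y_{lij}=(a_l)_{ij}$, which Theorem~\ref{th-2} provides.
\end{proof}

We turn to other applications of Theorem~\ref{th-2}. The first is the minimum-weight exact matching problem in graphs which need not be bipartite. Parallel edges are allowed, and weights may have either sign.

\begin{corollary}\label{cor-1}
Consider a graph with $N$ weighted and labelled edges. A randomized algorithm finds a perfect matching of least weight among those whose labels have a prescribed sum, or reports that there is none,
\begin{enumerate}
\renewcommand{\theenumi}{\roman{enumi}}
\item in time $(N+1)^{O(\log(k+2))}(\log W)^{O(1)}$, if the labels are nonnegative integers and the prescribed sum is $k$;
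\item in time $(N+1)^{O(\log2|\Gamma|)}(\log W)^{O(1)}$, if the labels belong to a group $\Gamma=\Z/q_1\times\cdots\times\Z/q_b$.
\end{enumerate}
In particular, the second problem is solvable in randomized polynomial time for every fixed finite abelian group.
\end{corollary}

\begin{proof}
We may assume that there are no loops or isolated vertices, and that the number of vertices is even. Work in a sufficiently large field of characteristic $2$. For an edge $e=uv$ with label $\ell_e$, let $B_e$ be the alternating matrix with entries $1$ at $(u,v)$ and $(v,u)$, and $0$ elsewhere.

In case~(i), delete the edges with $\ell_e>k$. The Pfaffian of $\sum_eX^{\ell_e}y_eB_e$ is the sum of $\prod_{e\in M}X^{\ell_e}y_e$ over the perfect matchings $M$. Its coefficient of $X^k$ is $(k+1,2)$-thin by Lemmas~\ref{l-pf} and~\ref{l-coef}, and is evaluated by interpolation from $Nk+1$ Pfaffians.

In case~(ii), we may assume $q_j\ge2$, so that $b\le\log|\Gamma|$. Use one indeterminate $X_j$ for each factor, with the labels represented in $\{0,\ldots,q_j-1\}$. Applying Lemma~\ref{l-coef} once for each $X_j$ shows that the generating polynomial of the admissible matchings is $(|\Gamma|,2)$-thin. It is evaluated by interpolation from at most $N^b|\Gamma|$ Pfaffians. In both cases, Theorem~\ref{th-2} applies.
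\end{proof}

Recall that a \emph{$T$-join} is a set of edges in which the vertices of odd degree are exactly those of $T$, loops counting twice. The complexity, for binary weights, of the first problem below with $g=1$ is raised in~\cite{EHTW25}; see also~\cite{SS22}. The second problem is that of the ground state of an Ising spin glass on a surface, without external field. Galluccio, Loebl and Vondr\'ak~\cite{GLV01} solved it on a fixed orientable surface for polynomially bounded weights.

\begin{corollary}\label{cor-2}
In a connected graph with $N$ weighted edges, a randomized algorithm finds, in time $(N+1)^{O(g+1)}(\log W)^{O(1)}$:
\begin{enumerate}
\renewcommand{\theenumi}{\roman{enumi}}
\item a $T$-join of least weight among those meeting $g$ given sets of edges with prescribed parities, if there is one;
\item a cut of maximum weight, if the graph is given with a cellular embedding in a closed surface of Euler characteristic $2-g$.
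\end{enumerate}
\end{corollary}

\begin{proof}
(i) We use the usual reduction to matchings. Create a node for each end of each edge. Join the two ends of an edge $e$ by an edge with the weight of $e$, whose label in $(\Z/2)^g$ records the given sets containing $e$. At each vertex $v$, add one extra node if necessary, so that the number of nodes at $v$ is odd exactly when $v\in T$. Join all nodes at $v$ pairwise, by edges of weight and label zero. A set of original edges extends by these new edges to a perfect matching if and only if it leaves an even number of nodes at each vertex, that is, if and only if it is a $T$-join. Apply Corollary~\ref{cor-1}(ii).

(ii) Over $\F_2$, the face boundaries span a subspace of the cycle space, of dimension one less than the number of faces. By Euler's formula, it has codimension $g$. Choose $g$ elements of the cycle space spanning a complement. A set of edges is a cut if and only if it is orthogonal to the cycle space. This means that it is an $\emptyset$-join of the dual graph, and that it meets each of the $g$ chosen sets evenly. Apply~(i) to the dual graph, with the opposite weights.
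\end{proof}

Finally, Theorem~\ref{th-2} and Lemma~\ref{l-pf} give at once the weighted form of Edmonds' problem on symbolic determinants, for coefficients of bounded rank. For a single Pfaffian with coefficients of rank two, this is weighted linear matroid parity, for which Iwata and Kobayashi~\cite{IK22} gave a deterministic algorithm.

\begin{corollary}\label{cor-3}
Fix $m$ and $r$. Let $f$ be a sum of $m$ determinants or Pfaffians of given matrices of the form $B_0+y_1B_1+\cdots+y_NB_N$, of order at most $n$, with $\rank B_i\le r$ for $i\ge1$. Suppose that a set $\Omega$ as in Theorem~\ref{th-2} is available. Then a randomized algorithm computes $\hat f(w)$ with a number of field operations polynomial in $n$, $N$ and $\log W$.
\end{corollary}

These results do not give a polynomial-time algorithm for all the coefficients of $P_A$. The algorithm of Theorem~\ref{th-1} is randomized, its exponent grows like $\log k$, and the constants in the exponent are large. The logarithm cannot be removed by lowering $c$ in Lemma~\ref{l-comp}: every multilinear polynomial in $\lfloor\log m\rfloor$ variables is $(m,1)$-thin, and its top Taylor coefficient is independent of the others. A polynomial bound along these lines would have to store only a small part of the jet.

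\end{document}
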